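\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lll}{The Lov\'asz local lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\chl}{\chi_\ell}

\title{A Local Criterion for List Colouring,\\ with Exact Bounds for Locally Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ have maximum degree $\Delta$. We prove that $G$ is $k$-choosable whenever each of its near-cliques has a $k$-colouring with colour classes of size at most $c\Delta/(\Delta+1-k)$. The bound on the size of the classes is optimal up to the constant $c$.
When the number of colours is within a small constant proportion of $\Delta$, this criterion settles three extremal problems, all for list colouring.
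In that range, Reed's conjecture and King's local strengthening of it hold for lists. Vu's conjecture holds in the exact form $\chl\le\Lambda+2$, where $\Lambda$ is the maximum codegree. A graph in which every vertex lies in fewer than $\binom k2$ triangles is $k$-choosable.
The last two bounds are attained. They replace the estimates of Hurley, de Joannis de Verclos and Kang, which were sharp to first order and did not apply to lists.
\end{abstract}

\section{Introduction}

Several well-known colouring problems are instances of one question.
\begin{quote}\em
If a graph of maximum degree $\Delta$ needs nearly $\Delta$ colours, must the reason be visible near a single vertex?
\end{quote}
Brooks' theorem~\cite{Bro41} says yes for $\Delta+1$ colours, when $\Delta\ge3$. Molloy and Reed~\cite{MoRe14} showed that, for large $\Delta$, the answer remains yes down to about $\Delta-\sqrt\Delta$ colours. Beyond this point it is no, and the colouring problem becomes NP-complete~\cite{EHK98}.

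With fewer colours, one usually restricts some measure of local density and asks how many colours can be saved. Three standard measures are the number of edges in a neighbourhood, the clique number and the codegree. Hurley, de Joannis de Verclos and Kang~\cite{HJK22} treated all three with one random colouring procedure. For the first and the third, their savings have the optimal leading term as the restriction becomes vacuous. They left open the true extremal functions, and asked for bounds of the same quality on the list chromatic number $\chl$.

We show that the question above still has a positive answer when a linear number of colours is saved, provided that the local colourings have small colour classes. Given a bound $\Delta$ on the maximum degree, call a vertex set $S$ an \emph{$\eps$-near-clique} if every vertex of $S$ is nonadjacent to at most $\eps\Delta$ other vertices of $S$. Such a set has at most $(1+\eps)\Delta+1$ vertices.

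\begin{theorem}\label{thm:main}
For each $\eps>0$ there is $c>0$ such that the following holds. Let $\Delta$, $k$ and $M$ be positive integers with
\[
M\,(\Delta+1-k)\le c\Delta,
\]
and let $G$ be a graph of maximum degree at most $\Delta$. If every $\eps$-near-clique of $G$ can be partitioned into at most $k$ independent sets, each of size at most $M$, then $\chl(G)\le k$.
\end{theorem}

\noindent
The hypothesis concerns ordinary colourings of small subgraphs, while the conclusion concerns list colourings of the whole graph. No colour is lost in passing from one to the other. The relation between $M$ and $k$ is optimal apart from the value of $c$. This is shown by a standard gadget, the \emph{reducer} of~\cite{MoRe14}.

\begin{proposition}\label{prop:sharp}
Let $M\ge2$, $k\ge M^2$ and $\Delta=k-1+\lceil k/M\rceil$, so that $M(\Delta+1-k)\le\Delta$. There is a graph of maximum degree $\Delta$ that is not $k$-colourable, although each of its $\frac14$-near-cliques can be partitioned into at most $k$ independent sets of size at most $M$.
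\end{proposition}
\begin{proof}
Take disjoint cliques $Q$ and $Q'$ of sizes $k$ and $k-1$, and split $Q$ into nearly equal parts $Q_1,\dots,Q_M$. Add independent vertices $y_1,\dots,y_M$, joining $y_i$ to $Q_i\cup Q'$. In a $k$-colouring, $Q'$ forces all the $y_i$ to share a colour. That colour cannot appear on $Q$, which is impossible.

A $\frac14$-near-clique misses a vertex of $Q\cup Q'$. If it misses one in $Q$, give the $y_i$ a colour of their own. If it misses one in $Q'$, colour $Q$ first. Give $y_1$ a colour from $Q_2$, give $y_2,\dots,y_M$ one colour from $Q_1$, and use the other $k-2$ colours on what remains of $Q'$.
\end{proof}

For $M=2$, the hypothesis of Theorem~\ref{thm:main} is a statement about matchings in the complement of $G$. This case yields the three theorems below, in which $c_0>0$ is one absolute constant and $G$ has maximum degree at most $\Delta$. We stress that $c_0$ is small. We do not prove the conjectures of Reed and Vu in general, only in the regime where the number of colours is at least $(1-c_0)(\Delta+1)$.

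\subsubsection*{Structure of the paper}

Subsections~\ref{sub:sparse}--\ref{sub:vu} state the three applications and their background, and Subsection~\ref{sub:prelim} collects tools. Section~\ref{sec:proof} outlines and then proves Theorem~\ref{thm:main}. Section~\ref{sec:app} derives the applications, together with one for graphs without large induced stars.

\subsection{Bounded local density}\label{sub:sparse}

A graph is \emph{$\sigma$-sparse} if each neighbourhood spans at most $(1-\sigma)\binom\Delta2$ edges. Molloy and Reed~\cite{MoRe97} proved that this saves $\Omega(\sigma\Delta)$ colours. The constant was improved by Bruhn and Joos~\cite{BrJo18}, and then by Bonamy, Perrett and Postle~\cite{BPP22}, whose bound also holds for lists. The bound of~\cite{HJK22} is $\chi\le(1-\sigma/2+\sigma^{3/2}/6+o(1))\Delta$. A clique with pendant vertices gives the lower bound $\lfloor\sqrt{1-\sigma}\,\Delta\rfloor$. For small $\sigma$, cliques turn out to be exactly extremal, even for lists.

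\begin{theorem}\label{thm:sparse}
If $k\ge(1-c_0)(\Delta+1)$ is an integer and every vertex of $G$ lies in fewer than $\binom k2$ triangles, then $\chl(G)\le k$. In particular, if $G$ is $\sigma$-sparse with $\sigma\le c_0$, then $\chl(G)\le\sqrt{1-\sigma}\,\Delta+2$.
\end{theorem}

\noindent
The graph $K_{k+1}$ shows that $\binom k2$ triangles cannot be allowed.

\subsection{Reed's conjecture for lists}\label{sub:reed}

\begin{conj}[Reed~\cite{Ree98}]
Every graph satisfies $\chi\le\lceil(\Delta+1+\omega)/2\rceil$.
\end{conj}

\noindent
Reed proved this, without the ceiling, for large $\Delta$ and $\omega\ge(1-10^{-8})\Delta$; see also~\cite{KiRe16}. It follows that $\chi\le\lceil(1-\zeta)(\Delta+1)+\zeta\omega\rceil$ for some $\zeta>0$. The value $\zeta=0.119$ was obtained for large $\Delta$ in~\cite{HJK22}, and Murff and Arsiwalla~\cite{MuAr26} recently obtained $\zeta=1/4$ for all graphs.

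King~\cite{Kin09} proposed a local form of the conjecture. It uses the degree $d(v)$ and the size $\omega(v)$ of a largest clique containing $v$. For list colouring, Delcourt and Postle~\cite{DePo17} announced the value $\zeta=1/13$, and Kelly and Postle~\cite{KePo20} proved a local result with a smaller $\zeta$. We obtain the full coefficient $1/2$, locally and for lists, in a range of the same kind as Reed's.

\begin{theorem}\label{thm:reed}
We have
\[
\chl(G)\le\max\left\{\lceil(1-c_0)(\Delta+1)\rceil,\ \max_{v}\left\lfloor\frac{d(v)+1+\omega(v)}2\right\rfloor\right\}.
\]
In particular, $\chl(G)\le(\Delta+1+\omega(G))/2$ whenever $\omega(G)\ge(1-c_0)(\Delta+1)$.
\end{theorem}

\subsection{An exact form of Vu's conjecture}\label{sub:vu}

\begin{conj}[Vu~\cite{Vu02}]
Fix $\zeta>0$. If any two vertices have at most $\zeta\Delta$ common neighbours, then $\chl\le(\zeta+o(1))\Delta$.
\end{conj}

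\noindent
For $\zeta=1-\sigma$, it was shown in~\cite{HJK22} that $\chi\le(1-\sigma+O(\sigma^{3/2})+o(1))\Delta$. For $\zeta$ close to $1$ we prove the conjecture in its original list form and remove the error term. Only adjacent pairs need to be restricted.

\begin{theorem}\label{thm:vu}
If every edge of $G$ lies in at most $\Lambda$ triangles, where $\Lambda\ge(1-c_0)\Delta$ is an integer, then $\chl(G)\le\Lambda+2$.
\end{theorem}

\noindent
The bound is attained by $K_{\Lambda+2}$.

\subsection{Notation and probabilistic tools}\label{sub:prelim}

We write $N(v)$ for the open neighbourhood of $v$, and $e(S)$ for the number of edges inside $S$. For a function $f$ and a set $X$, we write $f(X)=\sum_{x\in X}f(x)$.

\begin{lll}[\cite{ErLo75}, see also~\cite{MoRe02}]
Consider finitely many events, each event $E$ being determined by a set $\mathrm{var}(E)$ of independent random variables. With positive probability none of them occurs, provided that either
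\begin{enumerate}
\item[(i)] each has probability at most $p$ and shares variables with at most $d$ others, where $4p(d+1)\le1$; or
\item[(ii)] every variable $X$ satisfies $\sum_{E:\,X\in\mathrm{var}(E)}2^{|\mathrm{var}(E)|}\,\Prob[E]\le1/2$.
\end{enumerate}
\end{lll}

\noindent
Form (ii) is the general local lemma with $x_E=2^{|\mathrm{var}(E)|}\Prob[E]$. Indeed, the product of $1-x_{E'}$ over the events $E'$ involving any one variable is at least $1/2$.

We also use the following facts about negative association~\cite{DuRa98}. Suppose that several objects independently choose at most one colour each. For each colour $a$, let $E_a$ be an event that depends only on the set of objects choosing $a$, and is increasing in that set. Then the indicators of the $E_a$ are negatively associated, so their sum obeys the usual upper and lower Chernoff bounds.

\section{From near-cliques to list colourings}\label{sec:proof}

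Like Reed~\cite{Ree98}, we split the graph into dense pieces and a remainder. A random partial colouring repeats colours around the remaining vertices, so that they can be coloured greedily at the end. The difficulty is that a piece may need every one of its $k$ colours. So we cannot allow even one colour to be excluded from a piece by the vertices around it.

We give each piece a \emph{palette}, consisting of colours that lie in nearly all of its lists. The hypothesis partitions the piece into at most $k$ \emph{classes}, each of which will be monochromatic. Most classes are single typical vertices, which we call \emph{plain}. The colouring is then built in five steps.
\begin{enumerate}
\item If a palette has only $k-r$ colours, colour $r$ plain vertices with colours from outside it.
\item Colour a small random part of the graph, to create repeated colours.
\item Colour the remaining classes that are not plain.
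\item Colour the remaining plain vertices by an exchange argument.
\item Colour everything else greedily.
\end{enumerate}
Steps 1--3 are arranged so that each unused palette colour stays available on a constant proportion of its piece. This holds for every piece and every colour, with no exceptions. Step~4 adapts the exchange argument used for the strong chromatic number by Haxell~\cite{Hax04} and by Aharoni, Berger and Ziv~\cite{ABZ07}.

\subsubsection*{Structure of the proof}

Subsection~\ref{sub:select} proves the selection lemma behind Steps 1, 3 and 4. Subsection~\ref{sub:pieces} constructs the pieces. Steps 1 and 2 occupy Subsections~\ref{sub:borrow} and~\ref{sub:random}, and Subsection~\ref{sub:finish} completes the proof.

\subsection{Independent transversals of small weight}\label{sub:select}

The next lemma puts no restriction on the number of weight functions that involve a given element. Only their total matters.

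\begin{lemma}\label{lem:select}
Let $X$ be a finite set partitioned into parts of size $N$, and let $\Gamma$ be a graph on $X$ of maximum degree at most $N/16$. Let $f_j:X\to[0,1]$ be finitely many functions with $\sum_jf_j(x)\le1$ for every $x$. Then $\Gamma$ has an independent set $T$, containing one element of each part, such that for every $j$
\[
f_j(T)\le\frac{48f_j(X)}N+15\sqrt{\max f_j}.
\]
\end{lemma}
\begin{proof}
For $i\ge1$ let $X_{j,i}=\{x:2^{-i}<f_j(x)\le2^{1-i}\}$ and $m_{j,i}=\lceil24|X_{j,i}|/N\rceil+i+2$. Call a set of elements from distinct parts \emph{forbidden} if it is an edge of $\Gamma$, or if it consists of $m_{j,i}+1$ elements of some $X_{j,i}$. Choose an element of each part uniformly and independently. A forbidden set $F$ is chosen with probability $N^{-|F|}$.

Fix $x$ and consider the sum of $(2/N)^{|F|-1}$ over the forbidden sets $F$ containing $x$. The edges contribute at most $1/8$. A set $X_{j,i}$ containing $x$ contributes, with $m=m_{j,i}$, at most
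\[
\binom{|X_{j,i}|}m\Big(\frac2N\Big)^m\le\Big(\frac{2e|X_{j,i}|}{mN}\Big)^m\le4^{-i-2}.
\]
For each $i$, fewer than $2^i$ of the sets $X_{j,i}$ contain $x$. So the sum is at most $1/8+1/16<1/4$. Hence, for each part, the sum of $(2/N)^{|F|}$ over the forbidden sets meeting it is at most $1/2$. By form (ii) of the local lemma, some choice $T$ contains no forbidden set.

Suppose that $f_j$ is not identically zero, and let $h$ be least with $X_{j,h}\neq\varnothing$. Then
\[
f_j(T)\le\sum_{i\ge h}2^{1-i}\Big(\frac{24|X_{j,i}|}N+i+3\Big)\le\frac{48f_j(X)}N+4(h+4)2^{-h}.
\]
The lemma follows, since $2^{-h}<\max f_j$ and $4(h+4)2^{-h/2}\le15$ for $h\ge1$.
\end{proof}

\subsection{Pieces, palettes and classes}\label{sub:pieces}

For the rest of this section, let $G$, $\Delta$, $k$ and $M$ be as in Theorem~\ref{thm:main}, and fix lists $L(v)$ of size exactly $k$. We may assume $k\le\Delta$, so that $\Delta\ge1/c$. After decreasing $\eps$, we may also assume that $\eps\le10^{-5}$ and that the hypothesis holds for $2\eps$-near-cliques. Put
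\[
\gamma=\frac\eps{100},\qquad\delta=\gamma^5,\qquad D=\max\{\Delta+1-k,\ \log^2\Delta\},\qquad s=\frac D{\gamma^3},\qquad t=\frac{100s}\delta.
\]
We take $c$ sufficiently small in terms of $\eps$, and asymptotic notation refers to $c\to0$. Thus $D$, $s$ and $t$ are all $o(\Delta)$. Considering the two possible values of $D$ in turn gives
\begin{equation}\label{eq:size}
\min\{M,21s+1\}\cdot t=o(\Delta).
\end{equation}

Call a vertex $z$ \emph{dense} if
\begin{equation}\label{eq:dense}
2e(N(z))\ge\Delta^2-10s\Delta\qquad\text{and}\qquad\sum_{x\in N(z)}|L(x)\setminus L(z)|\le20s\Delta.
\end{equation}
For such $z$, let $K(z)$ be the set of $x\in N(z)$ that have at least $(1-\delta/2)\Delta$ neighbours in $N(z)$ and satisfy $|L(x)\setminus L(z)|\le t$. By~\eqref{eq:dense}, we have $|N(z)|\ge\Delta-10s$ and $|N(z)\setminus K(z)|\le20s/\delta+\delta\Delta/5\le\delta\Delta/2$. So $K(z)$ is nonempty, and
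\begin{equation}\label{eq:core}
\text{every vertex of $K(z)$ has at least $(1-\delta)\Delta$ neighbours in $K(z)$.}
\end{equation}

Choose a maximal family of dense vertices $z$ whose sets $K(z)$ are pairwise disjoint. For each chosen $z$ we make the following definitions.
\begin{itemize}
\item The \emph{core} is $K=K(z)$. The \emph{halo} is the set of vertices with at least $(1-\eps)\Delta$ neighbours in $K$.
\item The \emph{piece} $B$ consists of the halo vertices $y$ with $|L(y)\setminus L(z)|\le t$. The other halo vertices are \emph{outliers}.
\item The \emph{palette} $C$ consists of the colours of $L(z)$ that are missing from the lists of at most $\gamma\Delta$ vertices of $K$. We put $r=k-|C|$.
\end{itemize}
We write $K_B$, $C_B$ and $r_B$ when the piece needs to be named. The halos are pairwise disjoint, and $K_B\subseteq B$. A vertex in no halo is called \emph{outer}.

No outer vertex is dense. Indeed, if $z'$ is dense then $K(z')$ meets some core $K$. Applying~\eqref{eq:core} to a common vertex gives $|K\cap K(z')|\ge(1-2\delta)\Delta$, so $z'$ lies in the halo of $K$.

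All lists have the same size, so $|L(x)\setminus L(z)|=|L(z)\setminus L(x)|$. Hence~\eqref{eq:dense} gives $0\le r\le20s/\gamma\le t/2$. It follows that the list of a vertex of $B$ misses at most $t$ colours of $C$, while the list of an outlier in the same halo misses at least $t/2$.

\begin{lemma}\label{lem:classes}
Each piece $B$ has a partition into at most $k$ independent sets, called its \emph{classes}, with the following properties.
\begin{enumerate}
\item[(a)] Each class has at most $2\eps\Delta$ neighbours outside the halo.
\item[(b)] For each class, at least $0.9\Delta$ colours of $C_B$ lie in the lists of all its vertices.
\item[(c)] At most $84s$ vertices lie in classes of size greater than one.
\end{enumerate}
\end{lemma}
\begin{proof}
A halo vertex has at most $\eps\Delta$ neighbours outside the halo. So if $|B|\le k$ we can use singletons. Assume that $|B|>k$.

At most $10s\Delta$ edges leave $N(z)$, so the halo has at most $20s$ vertices outside $N(z)$. Thus $|B|\le\Delta+20s\le k+21s$, and $B$ is a $2\eps$-near-clique. Take the partition given by the hypothesis, and refine it to have exactly $k$ sets. Now each set has size at most $\min\{M,21s+1\}$, and at most $42s$ vertices are not singletons.

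Suppose that one of these vertices, $y$, has at least $100s$ neighbours outside the halo. As $|B|>k\ge\Delta-s$, it has at least $99s$ nonneighbours in $B$, of which at least $57s$ are singletons. We can therefore remove every such $y$ from its set and pair it with a singleton nonneighbour of its own. The number of sets does not increase, and (c) holds.

Each resulting set either has at most two vertices, or has at most $\min\{M,21s+1\}$ vertices, each with fewer than $100s$ neighbours outside the halo. Now (a) and (b) follow from~\eqref{eq:size}.
\end{proof}

Fix such partitions. A vertex is \emph{plain} if it lies in a core and forms a class by itself. Each piece has at least $(1-2\delta)\Delta$ plain vertices and at most $3\delta\Delta$ others.

A \emph{unit} is a class or a single outer vertex. Thus the units partition the vertices other than the outliers. Two units \emph{conflict} if they lie in the same piece or are joined by an edge. A \emph{good colouring} assigns colours to some of the units, so that conflicting units get different colours and the colour of a unit lies in the lists of all its vertices. It gives a partial proper $L$-colouring of $G$.

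For a piece $B$ and a unit $u$ not in $B$, the \emph{weight} $w_B(u)$ is the number of vertices of $K_B$ with a neighbour in $u$, divided by $\Delta$. For $u$ in $B$ we put $w_B(u)=0$. By~\eqref{eq:core}, Lemma~\ref{lem:classes}(a) and the definition of a halo,
\begin{equation}\label{eq:weights}
w_B(u)\le1-\eps,\qquad\sum_uw_B(u)\le\delta\Delta,\qquad
\sum_Bw_B(u)\le\begin{cases}\delta&\text{if $u$ is plain,}\\2\eps&\text{if $u$ is a class,}\\1&\text{always.}\end{cases}
\end{equation}

Call $u$ \emph{heavy for $B$} if $w_B(u)>\gamma$. Two units \emph{clash} if they conflict or are heavy for a common piece. By~\eqref{eq:weights}, at most $\delta\Delta/\gamma$ units are heavy for a given piece. So a unit clashes for the second reason with at most $\delta\Delta/\gamma^2=\gamma^3\Delta$ others, and with at most $2\Delta$ others altogether.

\subsection{Colours from outside the palettes}\label{sub:borrow}

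\begin{lemma}\label{lem:borrow}
There is a good colouring $\varphi_1$ with the following properties.
\begin{enumerate}
\item[(a)] It colours exactly $r_B$ plain vertices of each piece $B$, using colours outside $C_B$, and it colours nothing else.
\item[(b)] For each piece $B$, the units of any one colour have total weight $w_B$ at most $\gamma$.
\item[(c)] Let $Y$ be a set of the form $N(v)$ or $N(v)\setminus B$, where $v$ is a vertex and $B$ is a piece. If $Y$ contains $n$ plain vertices, then at most $n/5+D$ of them are coloured.
\end{enumerate}
\end{lemma}
\begin{proof}
Mark each plain vertex independently with probability $1/10$. We want each piece to have at least $\Delta/12$ marked vertices, and each set $Y$ as in (c) to have at most $n/5+D$. By the Chernoff bound, each requirement fails with probability $e^{-\Omega(D)}$. Each shares variables with $\Delta^{O(1)}$ others. As $D\ge\log^2\Delta$, the local lemma gives a marking that meets them all. We colour only marked vertices, so (c) will hold.

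Let $B$ be a piece with $m$ marked vertices. For each marked $x\in B$ choose $r_B$ colours $a\in L(x)\setminus C_B$, and call the pairs $(x,a)$ \emph{options}. There are $r_Bm$ options, and at most $m$ of any one colour.

We form groups of options, keeping those of the same colour together. A colour with at least $m/2$ options forms a group by itself. The other colours are collected greedily into groups of size between $m/2$ and $m$, until fewer than $m/2$ options remain. This produces at least $r_B$ groups. Keep $r_B$ of them, and trim each to size $N=\lceil\Delta/24\rceil$.

Apply Lemma~\ref{lem:select} with the groups of all the pieces as parts. Join two options in $\Gamma$ if they have the same vertex, or if they have the same colour and their vertices are adjacent and in different pieces. The maximum degree of $\Gamma$ is at most $t+\delta\Delta\le N/16$. For each piece $B$ and colour $a$, let $f_{B,a}$ take the value $w_B(x)$ on each option $(x,a)$, and $0$ on options of other colours.

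The transversal is a good colouring satisfying (a). By~\eqref{eq:weights}, each total in (b) is at most $48\cdot24\,\delta+15\sqrt\delta\le\gamma$.
\end{proof}

\subsection{One random round}\label{sub:random}

Let $u$ be a unit not coloured by $\varphi_1$. Let $A(u)$ be the set of colours that lie in the lists of all its vertices and are not used by $\varphi_1$ on a neighbour. If $u$ is a class, we keep only colours from the palette of its piece. By Lemmas~\ref{lem:classes} and~\ref{lem:borrow},
\[
0.7\Delta\le|A(u)|\le\Delta.
\]

A vertex $v$ is \emph{needy} if it is an outlier, or if it is outer and at least $k$ units meet $N(v)$. A colouring \emph{saves} the colour $a$ at $v$ if $a$ appears on two neighbours of $v$, or if $a\notin L(v)$ and $a$ appears on a neighbour of $v$. Our aim is to save $D$ colours at each needy vertex.

We first count the opportunities to do so. In the following definition, $u$ and $u'$ are distinct uncoloured units meeting $N(v)$. A \emph{$1$-pattern} at $v$ is a unit $u$ together with a colour in $A(u)\setminus L(v)$. A \emph{$2$-pattern} at $v$ is a pair $\{u,u'\}$ of units that do not clash, together with a colour in $A(u)\cap A(u')$.

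\begin{lemma}\label{lem:patterns}
For each needy vertex $v$ there is $j\in\{1,2\}$ such that the number of $j$-patterns at $v$ is at least $s\Delta^j/320$.
\end{lemma}
\begin{proof}
Suppose first that $v$ is an outlier in the halo of $B$, and let $a$ be one of the at least $t/2$ colours in $C_B\setminus L(v)$. The vertex $v$ has at least $(1-2\eps)\Delta$ uncoloured plain neighbours $x$ in $B$. By the definition of $C_B$ and Lemma~\ref{lem:borrow}(b), all but $2\gamma\Delta$ of them have $a\in A(x)$. So the number of $1$-patterns is at least $t\Delta/4$.

Now let $v$ be outer. Call a pair of uncoloured units \emph{useful} if both meet $N(v)$ and they do not clash. It is enough to find $s\Delta/16$ useful pairs. Indeed, if at least $s/32$ uncoloured units $u$ meeting $N(v)$ have $|A(u)\setminus L(v)|\ge\Delta/10$, then there are enough $1$-patterns. Otherwise, at least $s\Delta/32$ useful pairs consist of units with $|A(u)\cap L(v)|\ge0.6\Delta$. Each such pair has at least $\Delta/5$ colours in common, so there are enough $2$-patterns.

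At least $k$ units meet $N(v)$, so any $n$ neighbours of $v$ that are not outliers lie in at least $n-D$ units. By Lemma~\ref{lem:borrow}(c), for each piece $B$ the number of uncoloured units that meet $N(v)$ and are not in $B$ is therefore at least
\begin{equation}\label{eq:outside}
\tfrac45\big(k-|N(v)\cap B|\big)-2D.
\end{equation}

\emph{Case 1: some piece $B$ contains more than $\Delta/2$ neighbours of $v$.}
At least $\Delta/3$ of these are uncoloured and plain. Each of those clashes with at most $\delta\Delta$ units outside $B$. As $v$ is outer, $|N(v)\cap B|\le(1-\eps+3\delta)\Delta$, so~\eqref{eq:outside} is at least $\eps\Delta/3$. This gives at least $\eps\Delta^2/12\ge s\Delta$ useful pairs.

\emph{Case 2: Case 1 fails, and at least $s$ neighbours of $v$ lie in pieces.}
At least $4s/5-2D\ge s/2$ uncoloured classes meet $N(v)$. Each clashes with at most $(2\eps+\gamma^3)\Delta$ units outside its piece, while~\eqref{eq:outside} is at least $\Delta/3$. So each lies in at least $\Delta/4$ useful pairs, and there are at least $s\Delta/16$ useful pairs.

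\emph{Case 3: fewer than $s$ neighbours of $v$ lie in pieces.}
The set $N_0$ of outer neighbours of $v$ has size at least $\Delta-2s$. A vertex of $N_0$ that is heavy for some piece has at least $\gamma\Delta/2$ nonneighbours in $N_0$, and clashes with at most $\gamma^3\Delta$ of them. Hence every vertex of $N_0$ forms a useful pair with at least half of its nonneighbours in $N_0$. So we are done if $N_0$ contains at least $2s\Delta$ nonadjacent pairs.

Otherwise $2e(N_0)\ge\Delta^2-10s\Delta$. Since $v$ is not dense, the second inequality in~\eqref{eq:dense} fails for $v$, and so
\[
\sum_{x\in N_0}|L(x)\setminus L(v)|\ge18s\Delta.
\]
At most $10s\Delta$ edges leave $N_0$, and $\varphi_1$ colours no vertex of $N_0$. Thus $\sum_{x\in N_0}|L(x)\setminus A(x)|\le10s\Delta$, and the number of $1$-patterns is at least $8s\Delta$.
\end{proof}

The random colouring below has two cancellation rules. The first is essentially the usual one. The second protects the palettes. In it, a unit is compared only with units of no greater weight. This makes the chance of cancellation by a piece $B$ proportional to $w_B(u)$, so that it can be summed over all pieces.

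\begin{lemma}\label{lem:random}
The colouring $\varphi_1$ extends to a good colouring $\varphi_2$, in which every newly coloured unit $u$ has a colour from $A(u)$, with the following properties.
\begin{enumerate}
\item[(a)] At least $D$ colours are saved at each needy vertex.
\item[(b)] Each piece has at most $2\gamma\Delta$ newly coloured classes.
\item[(c)] For each piece $B$ and colour $a$, at most one newly coloured unit of colour $a$ is heavy for $B$. The other newly coloured units of colour $a$ have total weight $w_B$ at most $4\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p=\gamma/\Delta$. Independently, each uncoloured unit $u$ chooses at most one colour, each colour of $A(u)$ being chosen with probability $p$. The choice of $a$ by $u$ is \emph{cancelled} if either
\begin{enumerate}
\item[(1)] a unit that clashes with $u$ also chose $a$; or
\item[(2)] for some piece $B$ with $0<w_B(u)\le\gamma$, the units $u'$ that chose $a$ and satisfy $w_B(u')\le w_B(u)$ have total weight $w_B$ greater than $4\gamma$.
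\end{enumerate}
The surviving choices extend $\varphi_1$ to a good colouring. Rule (1) gives the first part of (c). For the second part, apply rule (2) to a survivor of greatest weight among those that are not heavy for $B$.

Fix a pattern with colour $a$, and condition on its units having chosen $a$. Let $u$ be one of them. Rule (1) cancels $u$ with probability at most $2\Delta p=2\gamma$. In rule (2) for a given $B$, the units of the pattern contribute at most $2\gamma$. By~\eqref{eq:weights}, the contribution of the other units has mean at most $\gamma\delta$ and variance at most $\gamma\delta\,w_B(u)$. By Chebyshev's inequality, it exceeds $2\gamma$ with probability at most $\delta w_B(u)/\gamma\le\gamma w_B(u)$. Summing over $B$, we see that $u$ is cancelled with conditional probability at most $3\gamma$.

Let $v$ be needy, and take $j$ from Lemma~\ref{lem:patterns}. Let $n_a$ be the number of $j$-patterns at $v$ with colour $a$, and put
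\[
\mu=p^j\sum_an_a\ge\frac{\gamma^2s}{320}\ge2D.
\]
Let $E_a$ be the event that all units of one of these $n_a$ patterns choose $a$. Let $F_a$ be the event that this happens for a pattern in which some unit is cancelled. If $E_a$ occurs and $F_a$ does not, then $a$ is saved at $v$.

The previous paragraph gives $\Prob[F_a]\le6\gamma n_ap^j$. For a lower bound on $\Prob[E_a]$, ask that the units of a given pattern be the only units meeting $N(v)$ to choose $a$. These events are disjoint, so $\Prob[E_a]\ge(1-\gamma)n_ap^j$.

Both $E_a$ and $F_a$ depend only on the set of units choosing $a$, and both are increasing in it. By negative association, with probability $1-e^{-\Omega(D)}$ at least $3\mu/4$ of the $E_a$ and at most $\mu/4$ of the $F_a$ occur. In that case (a) holds at $v$.

A piece has at most $\Delta$ classes, so (b) fails for it with probability $e^{-\Omega(\Delta)}$. Any two vertices of a piece have a common neighbour. Hence each of these bad events depends only on units within bounded distance, and shares variables with $\Delta^{O(1)}$ others. The local lemma completes the proof.
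\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:finish}

We next colour the remaining classes that are not plain.

\begin{lemma}\label{lem:nonplain}
The colouring $\varphi_2$ extends to a good colouring $\varphi_3$ by giving a palette colour to each uncoloured class that is not plain, so that the following holds. For each piece $B$ and each $a\in C_B$, at least $\eps\Delta/2$ uncoloured plain vertices of $B$ have $a$ in their list and have no neighbour of colour $a$ outside $B$.
\end{lemma}
\begin{proof}
Let $u$ be an uncoloured class that is not plain. Start with the $0.9\Delta$ palette colours given by Lemma~\ref{lem:classes}(b). Discard those used on units that conflict with $u$; there are at most $(2\gamma+2\eps)\Delta$ of them. For each piece $B$ with $w_B(u)>\gamma^3$, also discard the colours of all coloured units that are heavy for $B$. By~\eqref{eq:weights}, this removes at most $\gamma^{-3}\cdot\delta\Delta/\gamma=\gamma\Delta$ further colours. So we can keep $N=\lceil\Delta/2\rceil$ options $(u,a)$ for $u$, and these form one part.

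Join two options in $\Gamma$ if they have the same colour and their units conflict. The maximum degree is at most $(3\delta+2\eps)\Delta\le N/16$. Apply Lemma~\ref{lem:select}, with the functions $f_{B,a}$ defined from the weights $w_B$ as before. The transversal defines $\varphi_3$.

Fix $B$ and $a\in C_B$. If $\varphi_2$ gives $a$ to a unit that is heavy for $B$, then $\max f_{B,a}\le\gamma^3$. The units that have just received $a$ then have total weight at most $96\delta+15\gamma^{3/2}\le\gamma$. Otherwise their total weight is at most $96\delta+15\sqrt{2\eps}\le1/5$.

Add the contributions from Lemmas~\ref{lem:borrow}(b) and~\ref{lem:random}(c), recalling that a heavy unit has weight at most $1-\eps$. In either case, at most $(1-\eps+6\gamma)\Delta$ vertices of $K_B$ have a neighbour of colour $a$ outside $B$.

At least $(1-2\delta-2\gamma)\Delta-r_B\ge(1-3\gamma)\Delta$ plain vertices of $B$ are uncoloured, and at most $\gamma\Delta$ of them lack $a$ in their list. This leaves at least $(\eps-10\gamma)\Delta\ge\eps\Delta/2$ vertices.
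\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a plain vertex \emph{movable} if $\varphi_3$ does not colour it. Consider the good colourings that extend $\varphi_3$ by giving some movable vertices colours from their palettes. Let $\varphi$ be one that colours as many as possible. We claim that it colours them all.

Suppose that a movable vertex $v$ in a piece $B_0$ is uncoloured. The piece has at most $k=|C_{B_0}|+r_{B_0}$ classes, and $r_{B_0}$ of them have colours outside the palette. So some $a\in C_{B_0}$ is unused on $B_0$. Let $\mathcal B$ consist of $B_0$ and all pieces with a movable vertex of colour $a$. Put $v_{B_0}=v$. For every other $B\in\mathcal B$, let $v_B$ be its unique vertex of colour $a$.

For $B\in\mathcal B$, call a movable vertex $x\in B\setminus\{v_B\}$ a \emph{candidate} if
\begin{itemize}
\item $a\in L(x)$, and no neighbour of $x$ has colour $a$ under $\varphi_3$; and
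\item either $x$ is uncoloured, or $\varphi(x)$ lies in $L(v_B)$ and appears on no neighbour of $v_B$ outside $B$.
\end{itemize}
The colouring $\varphi_3$ does not use $a$ on $B$, so by Lemma~\ref{lem:nonplain} at least $\eps\Delta/2-1$ vertices satisfy the first condition. The coloured movable vertices of $B$ have distinct colours from $C_B$, so at most $t+\delta\Delta$ vertices fail the second. Keep $N=\lceil\eps\Delta/3\rceil$ candidates from each $B\in\mathcal B$.

Join two candidates from different pieces in $\Gamma$ if they are adjacent in $G$. Also join $x\in B_0$ to $x'\in B\ne B_0$ if $v$ is adjacent to $v_B$ and $\varphi(x)=\varphi(x')$. The maximum degree of $\Gamma$ is at most $2\delta\Delta\le N/16$. So Lemma~\ref{lem:select}, with no weight functions, gives an independent transversal $(x_B)_{B\in\mathcal B}$.

Simultaneously for all $B\in\mathcal B$, give $x_B$ the colour $a$ and give $v_B$ the old colour of $x_B$. If $x_B$ had no colour, then $v_B$ is left uncoloured.

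The result is a good colouring. Within each piece the colours remain distinct. The vertices $x_B$ are pairwise nonadjacent, and every other vertex that now has colour $a$ received it from $\varphi_3$. The new colour of $v_B$ differs from $a$ and from the colours of its unchanged neighbours. Two of the vertices $v_B$ can be adjacent only if one of them is $v$, and then their new colours differ by the definition of $\Gamma$.

The number of coloured vertices has increased by one in $B_0$ and is unchanged in every other piece. This contradicts the choice of $\varphi$ and proves the claim.

All the pieces are now coloured. Colour the remaining outer vertices greedily, and then the outliers. An outer vertex that is not needy sees fewer than $k$ colours when its turn comes, since fewer than $k$ units meet its neighbourhood. At a needy vertex $y$, the $D$ colours saved by $\varphi_2$ are still saved. So at most $\Delta-D<k$ colours of $L(y)$ ever appear on its neighbours. Thus the greedy colouring succeeds, and $G$ is $L$-colourable.
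\end{proof}

\section{Applications of Theorem~\ref{thm:main}}\label{sec:app}

\subsection{Classes of size two}

Let $c$ be given by Theorem~\ref{thm:main} for $\eps=1/100$, and put $c_0=\min\{c/4,1/200\}$. One kind of subgraph accounts for all three applications.

\begin{lemma}\label{lem:join}
Let $k\ge(1-c_0)(\Delta+1)$ be an integer and suppose that $\chl(G)>k$. Then $G$ has disjoint nonempty vertex sets $Q_1,\dots,Q_q$, any two of them completely joined, such that $|Q_1|=|Q_2|=1$ and
\[
b:=\sum_i\big\lceil|Q_i|/2\big\rceil\ge k+1,\qquad m:=\sum_i\big\lfloor|Q_i|/2\big\rfloor\le\Delta/50.
\]
\end{lemma}
\begin{proof}
We have $k\le\Delta$, so $\Delta+1\ge200$. Apply Theorem~\ref{thm:main} with $M=2$. Some $\frac1{100}$-near-clique $S$ cannot be partitioned into at most $k$ independent sets of size at most two. Let $H$ be the complement of $G[S]$, and let $\nu$ be its matching number. Then $|S|-\nu\ge k+1$, and hence $\nu\le\Delta/50$.

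By the Tutte--Berge formula~\cite{Ber58}, there is $A\subseteq S$ such that the components $Q_1,\dots,Q_q$ of $H-A$ satisfy $\nu=|A|+m$. These sets are completely joined in $G$. We have $b=|S|-\nu$ and $m\le\nu$. The components with more than one vertex contribute at most $2m$ to $b$, so at least two components are single vertices.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:sparse}, \ref{thm:reed} and~\ref{thm:vu}}

In each proof, let $k$ be the asserted bound and suppose that $\chl(G)>k$. Take the sets from Lemma~\ref{lem:join}, with $Q_1=\{v\}$ and $Q_2=\{v'\}$. Their union has $b+m$ vertices, and each of $v$ and $v'$ is adjacent to all the others.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
The sets $Q_i$ of size greater than one contain at most $3m$ vertices in total. So the number of triangles containing $v$ is at least
\[
\binom{b+m-1}2-\binom{3m}2\ge\binom{b-1}2+m(b-1)-\frac{9m^2}2\ge\binom k2,
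\]
a contradiction. For the second assertion, take $k=\lfloor\sqrt{1-\sigma}\,\Delta\rfloor+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reed}]
One vertex from each $Q_i$ gives a clique containing $v$, so $b-m\le q\le\omega(v)$. Also $b+m\le d(v)+1$. Therefore $k+1\le b\le(d(v)+1+\omega(v))/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vu}]
The edge $vv'$ lies in at least $b-2\ge k-1=\Lambda+1$ triangles, a contradiction.
\end{proof}

\subsection{Graphs without large induced stars}

If large induced stars are excluded, the restriction on the size of the classes is automatic. The criterion then becomes necessary as well as sufficient.

\begin{cor}\label{cor:stars}
For each $\ell\ge2$ there is $c_\ell>0$ such that the following holds. Let $G$ have maximum degree at most $\Delta$ and no induced $K_{1,\ell}$, and let $k\ge(1-c_\ell)(\Delta+1)$. Then $G$ is $k$-choosable if and only if each of its $\frac1{4\ell}$-near-cliques is $k$-colourable. In particular, $\chl(G)=\chi(G)$ whenever $\chi(G)\ge(1-c_\ell)(\Delta+1)$.
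\end{cor}
\begin{proof}
We may assume $k\le\Delta$, so that $\Delta$ is large if $c_\ell$ is small. In a $\frac1{4\ell}$-near-clique with more than $k$ vertices, any $\ell$ vertices have a common neighbour. So its independent sets have size less than $\ell$. Smaller near-cliques can be partitioned into singletons. Now apply Theorem~\ref{thm:main} with $M=\ell$.
\end{proof}

\noindent
For $\ell=3$, this proves the conjecture of Gravier and Maffray~\cite{GrMa97} that claw-free graphs satisfy $\chl=\chi$, in the case where $\chi$ is close to $\Delta$.

\section{Conclusion}

When the number of colours is within a small constant proportion of $\Delta$, Theorem~\ref{thm:main} turns a list colouring problem into a packing problem on about $\Delta$ vertices. Other local parameters can be treated in the same way.

For example, it was asked in~\cite{HJK22} what happens under a bound on the local Hall ratio. Suppose that every subgraph $F$ of a closed neighbourhood has $|V(F)|/\alpha(F)\le\rho$, where $\rho$ is an integer with $(1-c_0)(\Delta+1)\le\rho\le\Delta+1$. Then $\omega\le\rho$, and Theorem~\ref{thm:reed} gives $\chl\le(\Delta+1+\rho)/2$. The coefficient $1/2$ is again optimal, by Reed's construction~\cite{Ree98}. Join a clique of size $a\ge(\Delta+1)/2$ to a graph on $\Delta+1-a$ vertices with independence number two and clique number $o(\Delta)$. The result has Hall ratio $a+o(\Delta)$ and chromatic number at least $(\Delta+1+a)/2$.

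The main limitation is the size of $c_0$, which we have not optimised. Near-cliques cannot be the only obstruction in the whole range. Blowing up each vertex of a $5$-cycle into a clique gives a graph with $\chi\ge\frac56(\Delta+1)$ whose $\eps$-near-cliques have at most $\frac23(\Delta+1)+3\eps\Delta$ vertices. It would be interesting to know whether the conclusions of Theorems~\ref{thm:sparse}, \ref{thm:reed} and~\ref{thm:vu} persist down to $(\frac56+o(1))\Delta$ colours.

\end{document}
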